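\documentclass{amsart}

\usepackage{amsthm,amsmath,amssymb,hyperref,enumerate}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem*{rmq}{Remark}

\theoremstyle{plain}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{theo}[defn]{Theorem}
\newtheorem{lemme}[defn]{Lemma}
\newtheorem*{introthm}{Theorem}

\newcommand{\set}[1]{\left\{ #1 \right\}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\At}{\widetilde{\mathrm{A}}_2}
\newcommand{\Ct}{\widetilde{\mathrm{C}}_2}
\newcommand{\Des}{\mathrm{A}_2}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Part}{\mathcal{P}}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}

\title{Non-Desarguesian planes in cocompact triangle buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

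\begin{document}

\begin{abstract}
The link of a vertex in a building of type $\At$ is a projective plane. We prove that every finite projective plane of prime power order occurs as a link in a building that admits a uniform lattice. The only non-Desarguesian plane previously known to occur was the Hughes plane of order $9$. For André, nearfield and Hughes planes, we construct vertex-transitive lattices in buildings all of whose links are the given plane. For an infinite family of nearfield planes, we construct torsion-free lattices in such buildings. This solves a problem of Kantor in infinitely many orders.
\end{abstract}

\maketitle
\tableofcontents


\section{Introduction}

Two things have long been known about the projective planes that appear as links in locally finite buildings of type $\At$. In a Bruhat--Tits building they are all Desarguesian. In a general building they are arbitrary, by the free construction of \cite{ronan86}, but that construction gives no control on automorphisms. In 1986, Kantor \cite[p.~124]{kantor} asked for finite chamber systems of type $\At$ with non-Desarguesian residues. In the formulation of \cite{radu}, the problem is to find a building with non-Desarguesian links that admits a uniform lattice. Radu \cite{radu} found one by a computer search. Its links are the Hughes plane of order $9$, and its lattice is simply transitive on the vertices, which also answers a question of \cite{howie}. To our knowledge, no other non-Desarguesian plane has been shown to occur since.

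Such lattices are of interest because they are exotic, for a reason that is visible in a single link. By \cite{bcl}, their linear representations have finite image. By the Normal Subgroup Theorem \cite{bfl,lw}, each of them is either residually finite or virtually simple. The second alternative is conjectured in \cite{bcl} to hold always, and in type $\Ct$ it has been confirmed for a few examples \cite{tmw,lw}.

Several explicit infinite families of lattices of type $\At$ are available. There are the arithmetic vertex-regular lattices of \cite{cmsz}, the panel-regular lattices of \cite{essert,witzel}, whose construction goes back to \cite{ronan84,kantor}, and the exotic vertex-regular lattices of \cite{loue}. Each of these uses a Singer group of every link, that is, a group acting regularly on its points. No finite non-Desarguesian plane with a Singer group is known, so all the resulting buildings are residually Desarguesian.

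In this paper, we show that the existence of a uniform lattice imposes no condition at all on a plane of prime power order. This covers every finite projective plane known at present. The point is that Singer groups are needed at only one of the three types of vertices.

\begin{introthm}
Let $\Pi$ be a projective plane of prime power order $q=p^e$, and let $n=q^2+q+1$. There exists a building of type $\At$ with a uniform lattice, in which the link of every vertex of type $0$ or $1$ is $\Pi$, and the link of every vertex of type $2$ is Desarguesian. The lattices in such buildings form at least
\[ \frac{1}{(n+2)\,|\Aut(\Pi)|}\left(\frac{(q-2)!}{e}\right)^{n} \]
quasi-isometry classes.
\end{introthm}

The last quantity is $\exp((1-o(1))\,q^3\log q)$, uniformly in $\Pi$. For comparison, the families of \cite{loue} and \cite{witzel} have $\exp(O(q))$ and $\exp(O(q\log q))$ members of order $q$.

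One may ask for more, namely that \emph{every} link be the given plane, as in Radu's example. We achieve this for three of the classical families of non-Desarguesian planes.

\begin{introthm}
Let $\Pi$ be a finite non-Desarguesian plane which is an André plane (for instance a Hall plane), a nearfield plane, or a Hughes plane over a Dickson nearfield. There exists a building of type $\At$, all of whose links are $\Pi$, with a uniform lattice that is transitive on the vertices. For Hughes planes, the vertex stabilisers have order $2$.
\end{introthm}

The lattices in these two theorems have torsion. Since they are not expected to be residually finite, one cannot count on removing it by passing to a subgroup of finite index. A separate construction gives finite chamber systems, which is what Kantor's problem asks for in its original wording.

\begin{introthm}
For every $a\geq 1$, there is a non-Desarguesian nearfield plane $\Pi$ of order $64^a$ and a building of type $\At$, all of whose links are $\Pi$, with a torsion-free lattice that is simply transitive on the vertices of each type.
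\end{introthm}

All three constructions are explicit, and none uses a computer. We do not obtain lattices that are simply transitive on the set of all vertices. For that stronger property, Radu's example remains the only non-Desarguesian one we know.

In Section \ref{sec:gen}, we explain how a finite complex whose links are quotients of generalized polygons unfolds to a building. In Section \ref{sec:any}, we apply this to an arbitrary plane. In Section \ref{sec:compl}, we give a procedure that completes a partially defined triangle presentation, and we use it to find triangle presentations invariant under a split torus. The second and third theorems are proved in Sections \ref{sec:trans} and \ref{sec:free}. In Section \ref{sec:other}, we turn to other link types, and show in particular that every finite generalized quadrangle occurs in a building of type $\Ct$ with a uniform lattice.

Some of our ingredients have close relatives in the literature. The use of Singer groups as vertex groups comes from \cite{ronan84,kantor,essert}. The complex of Section \ref{sec:any} is related to the construction in \cite{kpt} of three-dimensional designs from a design whose blocks are difference sets in a common group; here, each line has its own group. The invariant with which we distinguish buildings is the one used in \cite{loue} to detect exotic ones. Passing from one plane to another with the same quotient, as we do in Section \ref{sec:trans}, is the method of lifting quotients used in \cite{moorhouse} to search for new planes.


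\section{Generalities on triangle complexes}
\label{sec:gen}

In this section, we set up the local criterion that produces all of our buildings. We identify a generalized polygon with its incidence graph, so a plane is not distinguished from its dual, and $\Aut(\Pi)$ includes the dualities of $\Pi$. The Desarguesian plane of order $q$ is denoted by $\Des(\F_q)$. A \emph{uniform lattice} in a locally finite building is a group of automorphisms with finite vertex stabilisers and finitely many orbits of vertices.

A \emph{typed complex} is a connected $2$-dimensional complex $\Sigma$, obtained by gluing triangles along edges, in which every vertex has a type in $\Z/3\Z$ and the two ends of an edge have distinct types. Distinct cells may have the same boundary. The link $\Lk(y,\Sigma)$ of a vertex $y$ is the bipartite graph whose vertices are the edges at $y$ and whose edges are the triangles at $y$. It may have multiple edges.

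\begin{defn}
\label{def:models}
Let $\Sigma$ be a finite typed complex, and let $\Phi\subseteq\Sigma$ be a subcomplex containing all the vertices. A \emph{system of local models} on $(\Sigma,\Phi)$ assigns to each vertex $y$ a finite group $G_y$, a finite bipartite graph $L_y$ on which $G_y$ acts faithfully and preserves the two parts, and an isomorphism
\[ \pi_y : G_y\backslash L_y \to \Lk(y,\Sigma), \]
subject to the following conditions:
\begin{enumerate}
\item The vertices and edges of $L_y$ lying over $\Lk(y,\Phi)$ are fixed by $G_y$, and all the others have trivial stabiliser.
\item If $y$ and $y'$ are joined by an edge of $\Phi$, then $G_y=G_{y'}$.
\end{enumerate}
\end{defn}

\begin{prop}
\label{prop:unfold}
Consider a system of local models in which $L_y$ is a generalized $m_r$-gon whenever $y$ has type $r$, where $\frac1{m_0}+\frac1{m_1}+\frac1{m_2}\leq 1$. There exist a building $\Delta$ of type $(m_0,m_1,m_2)$ and a type-preserving uniform lattice $\Gamma\leq\Aut(\Delta)$, with $\Gamma\backslash\Delta=\Sigma$, such that:
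\begin{enumerate}
\item If $x$ is a vertex over $y$, then $\Gamma_x\cong G_y$, and there is an isomorphism $\Lk(x,\Delta)\cong L_y$ that commutes with the projections to $\Lk(y,\Sigma)$.
\item If every $G_y$ is trivial, then $\Gamma=\pi_1(\Sigma)$ is torsion-free.
\item Let $\rho$ be an automorphism of order $3$ of $(\Sigma,\Phi)$ that adds $1$ to the types. If $G_{\rho y}=G_y$, $L_{\rho y}=L_y$ and $\pi_{\rho y}=\rho\circ\pi_y$ for all $y$, then $\rho$ lifts to an automorphism $\tilde\rho$ of $\Delta$ such that $\Gamma$ has index $3$ in $\langle\Gamma,\tilde\rho\rangle$.
\end{enumerate}
\end{prop}

\begin{proof}
We define a complex of groups over the poset of cells of $\Sigma$, in the sense of \cite[Chapter III.$\mathcal{C}$]{bh}. To a cell $c$ of $\Phi$ we attach the group $G_c$ common to its vertices, and to any other cell we attach the trivial group. The structure maps are identities or trivial inclusions.

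For each vertex $y$ and each vertex or edge $c$ of $\Lk(y,\Sigma)$, choose a lift $\tilde c$ in $L_y$. Its stabiliser is $G_c$. For each chain of cells $y<e<t$, choose $g_{y,e,t}\in G_y$ such that $g_{y,e,t}\tilde t$ is incident with $\tilde e$, taking $g_{y,e,t}=1$ when $t$ lies in $\Phi$. These are the twisting elements. They are compatible with the structure maps, because either $G_t=1$ or $g_{y,e,t}=1$. The cocycle condition is empty in dimension $2$.

In the local development at $y$, the link has the cosets $gG_e$ as vertices and the cosets $gG_t$ as edges, and $gG_t$ is attached to $g\,g_{y,e,t}^{-1}G_e$. Hence $gG_c\mapsto g\tilde c$ is an isomorphism from this link onto $L_y$.

Give each triangle the Euclidean or hyperbolic metric with angle $\pi/m_r$ at its vertex of type $r$. A generalized $m_r$-gon has girth $2m_r$, so the local developments satisfy the link condition. By \cite[Theorem III.$\mathcal{C}$.4.17]{bh}, the complex of groups is developable, and its simply connected development $\Delta$ is CAT$(0)$. In particular $\Delta$ is simplicial, since geodesics are unique. Its links are generalized polygons and its type is not spherical, so it is a building by \cite[Theorem 1]{tits}.

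Let $\Gamma$ be the fundamental group of the complex of groups. It acts on $\Delta$ with quotient $\Sigma$ and satisfies (1). The kernel of the action lies in $G_y$ and acts trivially on $L_y$, so it is trivial. Property (2) holds because an isometry of finite order of $\Delta$ fixes a point, while the action is free in that case.

For (3), make the choices above at the vertices of type $0$ and transport them by $\rho$. Then $\rho$ is an automorphism of order $3$ of the complex of groups. The cells of $\Delta$ are classes of paths $\gamma$ in the complex of groups, issuing from a base point $y$. Choose a path $c$ from $y$ to $\rho y$ and put $\tilde\rho(\gamma)=c\,\rho(\gamma)$. This automorphism normalises $\Gamma$ and lifts $\rho$. Its cube is the element $c\,\rho(c)\rho^2(c)$ of $\Gamma$.
\end{proof}

Typed complexes with three vertices have a convenient description by triples. For a finite set $E$ and $F\subseteq E^2$, let $\G_F$ be the bipartite graph on two copies of $E$ with edge set $F$, as in \cite{loue}. When $\G_F$ is a plane, we regard the first entry of a pair as a line and the second as a point. Indices $r$ are always taken modulo $3$.

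\begin{defn}
Let $F_0,F_1,F_2\subseteq E^2$. A subset $T\subseteq E^3$ is a \emph{triangle system} compatible with $(F_0,F_1,F_2)$ if, for each $r$, the map $t\mapsto(t_r,t_{r+1})$ is a bijection from $T$ onto $F_r$. If $T$ is invariant under cyclic permutation of the entries, then the $F_r$ are all equal to one set $F$, and $T$ is a \emph{triangle presentation} compatible with $F$. We write $\Aut^+(T)$ for the stabiliser of $T$ in $\Sym(E)$.
\end{defn}

A triangle system defines a typed complex $\Sigma_T$. It has three vertices $y_0,y_1,y_2$, an edge $(r,x)$ from $y_{r-1}$ to $y_r$ for each $r$ and each $x\in E$, and a triangle with sides $(0,t_0)$, $(1,t_1)$, $(2,t_2)$ for each $t\in T$. The link of $y_r$ is $\G_{F_r}$.


\section{Lattices with a prescribed link}
\label{sec:any}

In this section, $\Pi$ is an arbitrary projective plane of order $q=p^e$, and $n=q^2+q+1$. Our goal is the following.

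\begin{theo}
\label{thm:any}
There exists a building of type $\At$ with a uniform lattice, whose links are $\Pi$ at the vertices of types $0$ and $1$, and $\Des(\F_q)$ at the vertices of type $2$. The lattices in such buildings form at least
\[ \frac{1}{(n+2)\,|\Aut(\Pi)|}\left(\frac{(q-2)!}{e}\right)^{n} \]
quasi-isometry classes.
\end{theo}

Let $\Sigma_\Pi$ be the typed complex with the following cells:
\begin{itemize}
\item vertices $v_0$ and $v_1$ of types $0$ and $1$, and a vertex $w_\ell$ of type $2$ for each line $\ell$ of $\Pi$;
\item an edge $e_P$ from $v_0$ to $v_1$ for each point $P$, and edges $f_\ell$ from $v_0$ to $w_\ell$ and $f'_\ell$ from $w_\ell$ to $v_1$ for each line $\ell$;
\item a triangle with sides $e_P$, $f_\ell$, $f'_\ell$ for each incident pair $P\in\ell$.
\end{itemize}
The links of $v_0$ and $v_1$ are both equal to $\Pi$. The link of $w_\ell$ consists of the two vertices $f_\ell$ and $f'_\ell$, joined by $q+1$ edges indexed by the points of $\ell$.

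This last graph is a quotient of the Desarguesian plane. Indeed, by \cite{singer} there is a subset $S\subseteq\Z/n\Z$ with $q+1$ elements such that
\[ L=\G_F, \qquad F=\set{(x,x+s): x\in\Z/n\Z,\ s\in S}, \]
is isomorphic to $\Des(\F_q)$. The group $\Z/n\Z$ acts freely on the vertices and edges of $L$. The quotient consists of two vertices joined by $q+1$ edges indexed by $S$.

\begin{defn}
A \emph{marking} of $\Pi$ is a family $\mu=(\mu_\ell)$ of bijections $\mu_\ell:\ell\to S$, one for each line $\ell$. No compatibility between different lines is required.
\end{defn}

\begin{prop}
\label{prop:marking}
Every marking $\mu$ gives rise to a building $\Delta_\mu$ of type $\At$ and a uniform lattice $\Gamma_\mu$ with $\Gamma_\mu\backslash\Delta_\mu=\Sigma_\Pi$. The links of $\Delta_\mu$ are $\Pi$ in types $0$ and $1$, and $\Des(\F_q)$ in type $2$.
\end{prop}

\begin{proof}
Let $\Phi$ be the set of vertices of $\Sigma_\Pi$. At $v_0$ and $v_1$, take the trivial group acting on $\Pi$. At $w_\ell$, take $\Z/n\Z$ acting on $L$. Identify the quotient with $\Lk(w_\ell,\Sigma_\Pi)$ by sending the orbit of lines to $f_\ell$, the orbit of points to $f'_\ell$, and the edge with index $\mu_\ell(P)$ to the edge with index $P$. This is a system of local models, and Proposition \ref{prop:unfold} applies.
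\end{proof}

\begin{rmq}
Fix a point $P_0$. Collapsing the maximal tree formed by $e_{P_0}$ and the $f_\ell$ gives the presentation
\[ \Gamma_\mu=\big\langle\, x_P,\ y_\ell,\ s_\ell \ \big|\ x_{P_0}=1,\quad s_\ell^{\,n}=1,\quad x_P=s_\ell^{\,\mu_\ell(P)}y_\ell\ \text{ for } P\in\ell \,\big\rangle. \]
\end{rmq}

To distinguish the buildings $\Delta_\mu$, we use the following invariant. Let $x$ and $x'$ be adjacent vertices of a building. The stabiliser of $x$ in the automorphism group of the link of $x'$ permutes the triangles that contain $x$ and $x'$. We denote the resulting permutation group by $Q(x,x')$.

Similarly, the stabiliser in $\Aut(L)$ of a line of $L$ permutes the edges at that line, which are indexed by $S$. Let $Q\leq\Sym(S)$ be the induced group. It does not depend on the line, because $\Z/n\Z$ is transitive on lines and preserves indices. The group $Q$ is $\mathrm{P\Gamma L}_2(\F_q)$ acting on the projective line. It has order $e(q-1)q(q+1)$ and is its own normaliser in $\Sym(S)$, see \cite[Section 4]{loue}. It therefore has $(q-2)!/e$ conjugates.

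\begin{lemme}
\label{lem:invariant}
Let $x\in\Delta_\mu$ be a vertex over $v_0$, and identify its link with $\Pi$. If $x_\ell$ is the neighbour of $x$ that corresponds to a line $\ell$, then $Q(x,x_\ell)=\mu_\ell^{-1}Q\mu_\ell$ as subgroups of $\Sym(\ell)$.
\end{lemme}

\begin{proof}
By Proposition \ref{prop:unfold}(1), the link of $x_\ell$ identifies with $L$ compatibly with the projections to $\Lk(w_\ell,\Sigma_\Pi)$. Under this identification $x$ is a line of $L$, and the triangle that corresponds to $P\in\ell$ is the edge at this line with index $\mu_\ell(P)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:any}]
The first assertion is Proposition \ref{prop:marking}. As $\mu$ varies, the family $\mathcal{Q}(\mu)=(\mu_\ell^{-1}Q\mu_\ell)_\ell$ takes $((q-2)!/e)^n$ values.

Fix $\mu$, and fix representatives for the $n+2$ orbits of $\Gamma_\mu$ on vertices. Let $\varphi:\Delta_{\mu'}\to\Delta_\mu$ be an isomorphism, and let $x\in\Delta_{\mu'}$ lie over $v_0$. After composing $\varphi$ with an element of $\Gamma_\mu$, we may assume that $\varphi(x)$ is one of the representatives. By Lemma \ref{lem:invariant}, the family $\mathcal{Q}(\mu')$ is determined by the vertex $\varphi(x)$ and by the induced isomorphism from $\Pi$ onto its link. Hence the markings $\mu'$ with $\Delta_{\mu'}\cong\Delta_\mu$ account for at most $(n+2)|\Aut(\Pi)|$ values of $\mathcal{Q}$.

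This gives the stated bound for the number of isomorphism classes of buildings. Finally, $\Gamma_\mu$ is quasi-isometric to $\Delta_\mu$, and quasi-isometric thick irreducible Euclidean buildings of dimension at least $2$ are isomorphic \cite[Theorem III]{kw}.
\end{proof}

Since $|\Aut(\Pi)|\leq 2\cdot n!=\exp(O(q^2\log q))$, the bound has the asymptotic form given in the introduction. The hypothesis on $q$ enters the construction only through the existence of some plane of order $q$ with a Singer group.


\section{Completion of triangle systems}
\label{sec:compl}

In this section, we show that it is often enough to construct a triangle system away from a coordinate triangle. The remaining flags can then be covered at the cost of removing a few triples.

Let $\Pi$ be a plane of order $q$. Let $A_1,A_2,A_3$ be three non-collinear points, which we call \emph{corners}, and let $\ell_i$ be the \emph{side} opposite to $A_i$. A point is \emph{generic} if it lies on no side, and a line is \emph{generic} if it contains no corner. The lines through $A_i$ other than the sides, and the points of $\ell_i$ other than the corners, are called \emph{special of class $i$}. The special lines of class $i$ partition the generic points, and the special points of class $i$ partition the generic lines.

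\begin{defn}
Let $E$ be a set with three partitions $\Part_1,\Part_2,\Part_3$. A subset $F\subseteq E^2$ is a \emph{truncation} of $\Pi$ if, for some choice of corners, $E$ can be identified both with the set of generic lines and with the set of generic points, in such a way that $F$ is the set of incident pairs and both partitions of class $i$ become $\Part_i$.
\end{defn}

\begin{prop}
\label{prop:complete}
For each $r$, let $F_r\subseteq E^2$ be a truncation of a plane $\Pi_r$, always with respect to the same partitions. Let $T$ be a triangle system compatible with $(F_0,F_1,F_2)$. Suppose that there are permutations $\varphi^i_r$ of $E$, for $i\in\set{1,2,3}$ and $r\in\Z/3\Z$, with the following properties:
\begin{enumerate}
\item The map $\varphi^i_r$ permutes the blocks of $\Part_i$.
\item The graphs of $\varphi^1_r,\varphi^2_r,\varphi^3_r$ are pairwise disjoint subsets of $F_r$. We denote their union by $M_r$.
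\item For each $t\in T$, we have $(t_r,t_{r+1})\in M_r$ either for all $r$ or for none.
\end{enumerate}
Then there is a triangle system $\hat T$, compatible with a triple $(\hat F_0,\hat F_1,\hat F_2)$ such that $\G_{\hat F_r}\cong\Pi_r$ for all $r$.
\end{prop}

\begin{proof}
Let
\[ \hat E=E\sqcup\Part_1\sqcup\Part_2\sqcup\Part_3\sqcup\set{o_1,o_2,o_3}. \]
We extend the two identifications attached to $F_r$, so that $\hat E$ indexes all lines and all points of $\Pi_r$. As a line of $\Pi_r$, a block $C\in\Part_i$ is the special line of class $i$ whose generic points form $C$, and $o_i$ is the side $\ell_i$. As a point of $\Pi_r$, a block $C\in\Part_i$ is the special point of class $i$ whose generic lines form $\varphi^i_{r+2}(C)$, and $o_i$ is the corner $A_i$. Let $\hat F_r\subseteq\hat E^2$ be the incidence relation of $\Pi_r$.

Let $\hat T$ consist of the following triples $t$, where $r$ and $i$ take all values:
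\begin{enumerate}[(a)]
\item the triples of $T$ with $(t_0,t_1)\notin M_0$;
\item the triples with $t_r\in\Part_i$, $t_{r+1}\in t_r$ and $t_{r+2}=\varphi^i_{r+1}(t_{r+1})$;
\item the triples with $t_r,t_{r+1}\in\Part_i$, $(t_r,t_{r+1})\in\hat F_r$ and $t_{r+2}=o_i$;
\item the six permutations of $(o_1,o_2,o_3)$.
\end{enumerate}
In each of these, all three consecutive pairs are incident. In case (b), the pair $(t_{r+2},t_r)$ lies in $\hat F_{r+2}$ because the generic lines through the point $t_r$ of $\Pi_{r+2}$ form the block $\varphi^i_{r+1}(t_r)$. The other cases are immediate.

It remains to check that each flag of $\Pi_r$ is equal to $(t_r,t_{r+1})$ for exactly one $t\in\hat T$.
\begin{itemize}
\item A flag in $F_r\setminus M_r$ occurs once in (a), by (3). A flag in $M_r$ occurs once in (b), by (2).
\item A special line with a generic point occurs once in (b). So does a generic line with a special point, because $\varphi^i_{r+2}$ maps each block bijectively onto a block.
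\item Special lines and special points are incident only within one class, and there the incidence is a bijection. So each such flag occurs once in (c). The same bijections show that each special line with its corner, and each side with one of its special points, occurs once in (c).
\item The flag $(\ell_i,A_j)$, with $i\neq j$, occurs once in (d).
\end{itemize}
There are no other flags.
\end{proof}

The triangle presentations of \cite{cmsz,loue} are invariant under a Singer group, which is a non-split torus. Our first application is an analogue for the split torus.

\begin{prop}
\label{prop:torus}
Let $q\geq5$ be a prime power. There is a triangle presentation $\hat T$, compatible with a set $\hat F$ with $\G_{\hat F}=\Des(\F_q)$, such that $\Aut^+(\hat T)$ contains the group of collineations
\[ (x,y)\mapsto(ax,by), \qquad a,b\in\F_q^\times. \]
\end{prop}

\begin{proof}
Take the origin and the points at infinity of the two axes as corners. Let $E=(\F_q^\times)^2$, seen as a multiplicative group, and let $\Part_1,\Part_2,\Part_3$ be the partitions by the values of $x$, $y$ and $x/y$. We index the generic line $x/a+y/b+1=0$ by $(a,b)$. Then
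\[ F=\set{(g,gs):g\in E,\ s\in S}, \qquad S=\set{(u,v)\in E:u+v+1=0}, \]
is a truncation of $\Des(\F_q)$.

The formula $\lambda(u,v)=(v/u,1/u)$ defines a permutation of $S$. We have $\lambda^2(u,v)=(1/v,u/v)$, so $\lambda^3=\mathrm{id}$ and $s\lambda(s)\lambda^2(s)=1$. As in \cite[Section 3]{loue}, it follows that
\[ T=\set{(g,gs,gs\lambda(s)):g\in E,\ s\in S} \]
is a triangle presentation compatible with $F$. The three pairs of such a triple have quotients $s$, $\lambda(s)$ and $\lambda^2(s)$.

A fixed point of $\lambda$ satisfies $v=u^2$, hence $u^2+u+1=0$. Since $|S|=q-2\geq3$, some $s\in S$ is not fixed. Put $\varphi^i_r(g)=g\lambda^i(s)$. These maps satisfy the three hypotheses of Proposition \ref{prop:complete}. The data do not depend on $r$ and $T$ is cyclically invariant, so the resulting $\hat T$ is a triangle presentation.

Finally, multiplication by $(a,b)\in E$ preserves $T$ and the partitions, and it commutes with each $\varphi^i_r$. Extend it to $\hat E$ by letting it act on blocks and fix each $o_i$. The extension acts on both lines and points as the collineation $(x,y)\mapsto(ax,by)$, and it preserves each of the families (a)--(d).
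\end{proof}


\section{Construction of vertex-transitive lattices}
\label{sec:trans}

In this section, we use the symmetries of a Desarguesian triangle presentation to replace its link by another plane.

Recall that a \emph{homology} is a collineation that fixes every point of a line, its axis, and every line through a point off the axis, its centre. A non-trivial homology fixes no other point or line. The plane over a left nearfield with multiplication $\circ$ has the homologies $(x,y)\mapsto(x,a\circ y)$, so case (2) below contains all finite non-Desarguesian nearfield planes. André and Hughes planes are recalled later in the section.

\begin{theo}
\label{thm:trans}
Let $\Pi$ be a non-Desarguesian plane of prime power order $q$. Assume that one of the following holds:
\begin{enumerate}
\item $\Pi$ is an André plane;
\item $\Pi$ has a group of $q-1$ homologies with a common centre and axis;
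\item $\Pi$ is a Hughes plane over a Dickson nearfield.
\end{enumerate}
Then there is a building of type $\At$, all of whose links are $\Pi$, with a vertex-transitive uniform lattice. In case (3), the vertex stabilisers have order $2$.
\end{theo}

\begin{defn}
A group $G$ of collineations of a plane $L$ is \emph{quasi-free} if the stabiliser of each point and each line is either trivial or equal to $G$. Its \emph{marked quotient} is the graph $G\backslash L$ together with the set of vertices that come from fixed points and fixed lines.
\end{defn}

A flag is then fixed by $G$ if both of its members are, and it has trivial stabiliser otherwise. Groups of homologies with a common centre and axis are quasi-free, and so are groups of order $2$.

\begin{prop}
\label{prop:twist}
Let $T$ be a triangle presentation compatible with $F\subseteq E^2$, where $\G_F$ is a finite plane, and let $G\leq\Aut^+(T)$ be quasi-free on $\G_F$. Let $H$ be a quasi-free group of collineations of a finite plane $\Pi$. If the marked quotients $G\backslash\G_F$ and $H\backslash\Pi$ are isomorphic, then there is a building of type $\At$, all of whose links are $\Pi$, with a vertex-transitive uniform lattice whose vertex stabilisers are isomorphic to $H$.
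\end{prop}

\begin{proof}
The group $G$ acts on $\Sigma_T$ and fixes its three vertices. Let $\Sigma=G\backslash\Sigma_T$, and let $\Phi$ be the image of the subcomplex fixed by $G$. Any two entries of a triple of $T$ determine the third, so a triangle is fixed as soon as two of its sides are. Hence $\Lk(y_r,\Sigma)=G\backslash\G_F$, and $\Lk(y_r,\Phi)$ is the image of the subgraph fixed by $G$. The given isomorphism therefore defines a system of local models with $G_{y_r}=H$ and $L_{y_r}=\Pi$ for all $r$.

As $T$ is cyclically invariant, the map $(r,x)\mapsto(r+1,x)$ defines an automorphism of $\Sigma_T$ of order $3$. It commutes with $G$, so it descends to an automorphism $\rho$ of $\Sigma$ as in Proposition \ref{prop:unfold}(3). The group $\langle\Gamma,\tilde\rho\rangle$ is transitive on the vertices of the resulting building. Its elements outside $\Gamma$ shift the types and fix no vertex, so its vertex stabilisers are those of $\Gamma$.
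\end{proof}

We now compute the marked quotients in the three cases. Let $K=\F_q$, let $k$ be a subfield, and let $N:K^\times\to k^\times$ be the norm. Let $j:K^\times\to\Gal(K/k)$ be a map that is constant on the fibres of $N$. The \emph{André plane} $\Pi_j$ is the projective completion of the affine plane $K^2$ with lines
\[ x=c, \qquad y=c, \qquad y=m\,x^{j(m)}+c, \]
where $c\in K$ and $m\in K^\times$, see \cite{andre,dembowski}. For $j\equiv\mathrm{id}$, this is $\Des(K)$. The maps $(x,y)\mapsto(ax,y)$ with $N(a)=1$ form a group $H$ of homologies of $\Pi_j$.

\begin{lemme}
\label{lem:andre}
The marked quotient $H\backslash\Pi_j$ does not depend on $j$.
\end{lemme}

\begin{proof}
The axis is the line $x=0$, and the centre is the point at infinity of the horizontal lines. The fixed subgraph is the same for all $j$. We label the remaining orbits as follows. The orbit of a point $(x,y)$ with $x\neq0$ has label $(N(x),y)$, and that of the point at infinity of slope $m\neq0$ has label $N(m)$. The orbit of a line $x=c$ with $c\neq0$ has label $N(c)$, and that of $y=m\,x^{j(m)}+c$ has label $(N(m),c)$.

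An orbit of points lies on a line through the centre, so a non-fixed line meets it at most once. Hence the quotient graph has no multiple edges. The point $(x,y)$ with $x\neq0$ lies on a line with label $(\kappa,c)$ if and only if $y\neq c$ and $N(y-c)=\kappa N(x)$, because $N(x^{j(m)})=N(x)$. This condition does not involve $j$. Every other flag contains a horizontal or vertical line, a point at infinity or a point of the axis, and these incidences do not involve $j$ either.
\end{proof}

\begin{lemme}
\label{lem:homology}
Let $H$ be a group of $q-1$ homologies of a plane $\Pi$ of order $q$, with a common centre and axis. Up to isomorphism, the marked quotient $H\backslash\Pi$ depends only on $q$.
\end{lemme}

\begin{proof}
Let $P$ be the centre, let $P_0,\dots,P_q$ be the points of the axis $\ell$, and let $m_i$ be the line $PP_i$. The fixed subgraph is the union of the paths $P,m_i,P_i,\ell$. The group $H$ acts regularly on the set $X_i$ of non-fixed points of $m_i$, and on the set $Y_i$ of non-fixed lines through $P_i$. The remaining edges of the quotient join $X_i$ to $m_i$, join $Y_i$ to $P_i$, and join $X_i$ to $Y_{i'}$ for $i\neq i'$, each with multiplicity one.
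\end{proof}

For Hughes planes, let $q=q_0^2$ with $q_0$ odd, let $k=\F_{q_0}$, and write $\bar x=x^{q_0}$. The Dickson nearfield is the set $K$ with the multiplication
\[ a\circ x=\begin{cases} ax & \text{if $a$ is a square,}\\ a\bar x & \text{otherwise.}\end{cases} \]
The points of the \emph{Hughes plane} are the orbits in $K^3\setminus\set{0}$ of the maps $x\mapsto a\circ x$, with $a\in K^\times$ acting on each coordinate. Its lines are given by the equations
\[ \alpha(x)+\beta(x)\circ t=0, \]
where $t\in K$ and $\alpha,\beta$ are independent linear forms with coefficients in $k$, see \cite{hughes} and \cite[Section 5.4]{dembowski}. Replacing $\circ$ by the field multiplication gives $\Des(K)$. On both planes, conjugation of the coordinates is a collineation of order $2$.

\begin{lemme}
\label{lem:hughes}
The Hughes plane and $\Des(K)$ have isomorphic marked quotients under conjugation.
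\end{lemme}

\begin{proof}
We regard points and lines as sets of non-zero vectors, and we represent each orbit by the union of its members. In both planes, the orbits of points are the sets $K^\times x\cup K^\times\bar x$.

Conjugation sends the line with data $(\alpha,\beta,t)$ to the line with data $(\alpha,\beta,\bar t)$. Since $\set{b\circ t,b\circ\bar t}=\set{bt,b\bar t}$ for all $b\in K$, the union of these two lines is the same set of vectors in both planes. The union determines the orbit, because a union of two lines contains no third line. This identifies the vertex sets of the two quotients.

In both planes a point has $q-1$ vectors and a line has $q^2-1$. So the size of the union tells whether an orbit is fixed, and the markings agree. In both planes, an orbit of points is adjacent to an orbit of lines if and only if the first set of vectors is contained in the second.

Finally, neither quotient has multiple edges. Indeed, every flag between the orbits of $P$ and $\ell$ lies in the orbit of $(P,\ell)$ or of $(P,\bar\ell)$. If both are flags and $\ell\neq\bar\ell$, then $P=\ell\cap\bar\ell$ is fixed, and the two flags are conjugate.
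\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trans}]
Since $\Pi$ is non-Desarguesian, we have $q\geq9$. In cases (1) and (2), let $T$ be the triangle presentation of Proposition \ref{prop:torus}. Let $G$ consist of the maps $(x,y)\mapsto(ax,y)$, where $N(a)=1$ in case (1) and $a\in K^\times$ is arbitrary in case (2). By Lemmas \ref{lem:andre} and \ref{lem:homology}, Proposition \ref{prop:twist} applies.

In case (3), let $E=\F_{q^3}^\times/\F_q^\times$, and let $S\subseteq E$ be the image of the non-zero elements of trace zero over $\F_q$. By \cite{cmsz}, see also \cite[Section 4]{loue}, the set
\[ T=\set{(x,xs,xs^{1+q}):x\in E,\ s\in S} \]
is a triangle presentation. Its graph is the plane of the $\F_q$-vector space $\F_{q^3}$, the point $y$ lying on the line $x$ when $\Tr(y/x)=0$. The involution $x\mapsto x^{q_0^3}$ of the field $\F_{q^3}$ preserves $S$, hence it preserves $T$. A basis of $\F_{q_0^3}$ over $k$ is also a basis of $\F_{q^3}$ over $K$, and in this basis the involution is conjugation of the coordinates. We conclude by Lemma \ref{lem:hughes} and Proposition \ref{prop:twist}.
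\end{proof}


\section{Construction of torsion-free lattices}
\label{sec:free}

In this section, we construct triangle systems whose three graphs are one and the same non-Desarguesian plane.

Let $q_0=4^a$ with $a\geq1$, let $q=q_0^3$, and let $k=\F_{q_0}\subseteq K=\F_q$. The group $\Gal(K/k)$ is generated by $\sigma:x\mapsto x^{q_0}$, which has order $3$. Fix a surjective homomorphism $\nu:K^\times\to\Z/3\Z$. Since $3$ divides $q_0-1$, the map $\nu$ is $\sigma$-invariant and vanishes on the kernel of the norm. Since $3$ divides $q_0^2+q_0+1$, it also vanishes on $k^\times$.

Let $\Pi$ be the André plane defined by $j(m)=\sigma^{\nu(m)}$. It is the plane over the Dickson nearfield with multiplication $m\circ x=m\,x^{j(m)}$. If $\nu(m)=1$ and $x$ is a cube outside $k$, then $m\circ x\neq x\circ m$. So this nearfield is not a field, and $\Pi$ is non-Desarguesian.

\begin{theo}
\label{thm:free}
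There is a finite typed complex with three vertices, all of whose links are $\Pi$. Its universal cover is a building of type $\At$, and its fundamental group is a torsion-free lattice that acts simply transitively on the vertices of each type.
\end{theo}

Let $E=(K^\times)^2$ and $S=\set{(u,v)\in E:u+v=1}$. For $g=(x,y)\in E$ and $t\in\Z/3\Z$, put
\[ g^\sigma=(x^\sigma,y^\sigma),\qquad \tau^t(g)=(x^{\sigma^t},y),\qquad \nu(g)=\nu(x/y),\qquad m(g)=y/x^{\sigma^{-\nu(g)}}. \]
Thus $m(g)$ is the unique $m$ with $y=m\circ x$. Let $\Part_1,\Part_2,\Part_3$ be the partitions of $E$ by the values of $x$, $y$ and $m(g)$.

Let $\beta_0=\beta_1=1$ and $\beta_2=-(q_0+1)$. Each $\beta_r$ is congruent to $1$ modulo $3$. Each is also prime to $q-1$, because $q-1$ is odd and congruent to $-2$ modulo $q_0+1$. For $s\in S$, define
\[ \psi_{r,s}:E\to E,\qquad \psi_{r,s}(g)=g\cdot\tau^{\nu(g)}(s)^{\beta_r}. \]
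This map adds $\nu(s)$ to the value of $\nu$, and on each fibre of $\nu$ it is multiplication by a constant. Hence it is a permutation of $E$. For fixed $r$, the graphs of the $\psi_{r,s}$ are pairwise disjoint. Let $F_r$ be their union.

\begin{lemme}
\label{lem:trunc}
Each $F_r$ is a truncation of $\Pi$ with respect to $\Part_1,\Part_2,\Part_3$.
\end{lemme}

\begin{proof}
Take the same corners as in Proposition \ref{prop:torus}. We index by $g=(b,c)$ the generic line through $(b,0)$ and $(0,c)$. The characteristic is $2$, so this line has slope $m(g)$ and equation
\[ (x/b)^{\sigma^{-\nu(g)}}+y/c=1. \]
Its generic points are the $g\cdot\tau^{\nu(g)}(s)$ with $s\in S$. Two generic points lie on a common special line of a given class when they have the same $x$, the same $y$, or the same $m(x,y)$. Two generic lines meet on the corresponding side when they have the same $b$, the same $c$, or the same $m(b,c)$. This proves the claim for $F_0=F_1$.

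The permutation $g\mapsto g^{\beta_2}$ of $E$ preserves $\nu$, so it carries $F_0$ to $F_2$. It satisfies $m(g^{\beta_2})=m(g)^{\beta_2}$, so it preserves the three partitions.
\end{proof}

For $s\in S$, define three elements of $S$ by
\[ (s_0,s_1,s_2)=\begin{cases}(s,s^\sigma,s) & \text{if } \nu(s)\in\set{0,1},\\ (s^\sigma,s,s) & \text{if } \nu(s)=2.\end{cases} \]
Since $\sigma$ preserves $S$ and $\nu$, each of the maps $s\mapsto s_r$ is a permutation of $S$. The construction rests on the following identity.

\begin{lemme}
\label{lem:identity}
For every $s\in S$, we have $\psi_{2,s_2}\circ\psi_{1,s_1}\circ\psi_{0,s_0}=\mathrm{id}_E$.
\end{lemme}

\begin{proof}
Let $s=(u,v)$ and $d=\nu(s)$. Let $g\in E$ and $t=\nu(g)$. The three maps are applied to elements at which $\nu$ takes the values $t$, $t+d$ and $t+2d$. So the composition multiplies $g$ by
\[ \tau^t(s_0)\cdot\tau^{t+d}(s_1)\cdot\tau^{t+2d}(s_2)^{\beta_2}. \]
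We write exponents in $\Z[\sigma]$, where $\beta_2$ acts as $-(1+\sigma)$. The second coordinate of the product is $v^{1+\sigma}v^{-(1+\sigma)}=1$. The first coordinate is $u^{\sigma^t\epsilon}$, where
\[ \epsilon=\begin{cases} 1+\sigma-(1+\sigma) & \text{if } d=0,\\ 1+\sigma^2-(1+\sigma)\sigma^2 & \text{if } d=1,\\ \sigma+\sigma^2-(1+\sigma)\sigma^4 & \text{if } d=2.\end{cases} \]
Since $\sigma^3=1$, we have $\epsilon=0$ in all three cases.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}]
Let
\[ T=\set{\big(g,\ \psi_{0,s_0}(g),\ \psi_{1,s_1}\psi_{0,s_0}(g)\big):g\in E,\ s\in S}. \]
By Lemma \ref{lem:identity}, the triples with a given parameter $s$ project bijectively, in positions $(r,r+1)$, onto the graph of $\psi_{r,s_r}$. As $s\mapsto s_r$ is a permutation of $S$, it follows that $T$ is a triangle system compatible with $(F_0,F_1,F_2)$.

The set $S\cap(k^\times)^2$ has $q_0-2\geq2$ elements. Choose distinct $s^{(1)}$ and $s^{(3)}$ in it, and let $s^{(2)}$ be any other element of $S$. Put
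\[ \varphi^i_r=\psi_{r,s^{(i)}_r}. \]
We check the hypotheses of Proposition \ref{prop:complete}.

For $i=1,3$, the element $s^{(i)}$ is fixed by $\sigma$ and $\tau$, so $\varphi^i_r$ is multiplication by a constant $(b,c)\in(k^\times)^2$. It preserves $\nu$, multiplies $x$ by $b$, and multiplies $m(g)$ by $c/b$. Hence it permutes the blocks of $\Part_1$ and those of $\Part_3$. The permutation $\varphi^2_r$ multiplies $y$ by a constant, so it permutes the blocks of $\Part_2$. This gives (1).

Property (2) holds because $s^{(1)}_r$, $s^{(2)}_r$ and $s^{(3)}_r$ are distinct. For a triple $t$ with parameter $s$, we have $(t_r,t_{r+1})\in M_r$ if and only if $s$ is one of the $s^{(i)}$. This gives (3).

By Lemma \ref{lem:trunc} and Proposition \ref{prop:complete}, we obtain a triangle system $\hat T$ whose three graphs are isomorphic to $\Pi$. The complex $\Sigma_{\hat T}$ has the required links. The remaining assertions follow from Proposition \ref{prop:unfold}, applied with trivial groups.
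\end{proof}


\section{Other link types}
\label{sec:other}

The complex $\Sigma_\Pi$ of Section \ref{sec:any} makes sense for any incidence structure. For generalized polygons, it gives the following.

\begin{theo}
\label{thm:other}
Let $L$ be a finite thick generalized $m$-gon with $s+1$ points on each line.
\begin{enumerate}
\item If $m\geq4$, there is a building of type $(m,m,2)$ with a uniform lattice, whose links in the three types are $L$, $L$ and the complete bipartite graph $K_{s+1,s+1}$.
\item If $m\geq3$ and $s$ is a prime power, there is a building of type $(m,m,3)$ with a uniform lattice, whose links in the three types are $L$, $L$ and $\Des(\F_s)$.
\end{enumerate}
In particular, every finite thick generalized quadrangle is the link of all special vertices in a building of type $\Ct$ with a uniform lattice.
\end{theo}

\begin{proof}
In $\Sigma_L$, the links of $v_0$ and $v_1$ are $L$, and the link of $w_\ell$ consists of two vertices joined by $s+1$ edges. This graph is the quotient of $K_{s+1,s+1}$ by a free action of $\Z/(s+1)\Z$. When $s$ is a prime power, it is also the quotient of $\Des(\F_s)$ by a Singer group. Take these as local models at the vertices $w_\ell$, and apply Proposition \ref{prop:unfold} as in the proof of Proposition \ref{prop:marking}.
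\end{proof}

\begin{rmq}
Apart from the types $(4,4,2)$ and $(3,3,3)$, the buildings in Theorem \ref{thm:other} are CAT$(-1)$, so their lattices are hyperbolic groups. For example, let $L$ be a generalized quadrangle of order $(q,q)$, with $q\geq7$ a prime power. The links in (2) have spectral gaps $1-\frac{\sqrt{2q}}{q+1}$ and $1-\frac{\sqrt q}{q+1}$, which both exceed $\frac12$. By Żuk's criterion \cite[Chapter 5]{bhv}, the lattice is then a hyperbolic group with Kazhdan's property (T).
\end{rmq}

Two questions are left open. We do not know whether every plane of prime power order can be the link of \emph{all} the vertices of a building with a uniform lattice. Nor do we know whether infinitely many non-Desarguesian planes support a triangle presentation. The system in Theorem \ref{thm:free} is not cyclically invariant, while the lattices in Theorem \ref{thm:trans} have non-trivial vertex stabilisers.


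\end{document}
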